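\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\def\p{\partial}
\def\ve{\varepsilon}
\def\T{\mathbb{T}}
\def\mo{\mathcal{O}}
\def\A{\mathcal{A}}
\def\C{\mathcal{C}}
\def\D{\mathcal{D}}
\def\dg{\dagger}
\def\la{\langle\!\langle}
\def\ra{\rangle\!\rangle}
\def\Re{\operatorname{Re}}

\begin{document}

\title{Blowup of small smooth solutions of 3-D null-form wave equations and Chaplygin gases in spherical shells with Neumann boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the null condition does not prevent the blowup of small smooth solutions of a conservative wave equation when the waves are confined. There are spherical shells $\{a<|x|<1\}$, with $a$ arbitrarily small, in which the following holds. The 3-D Euler system of Chaplygin gases with the slip boundary condition has irrotational data, arbitrarily close to the static state in $C^\infty$, for which the density becomes infinite in finite time. The relativistic membrane equation with the Neumann boundary condition has arbitrarily small data for which the surface ceases to be timelike in finite time. Our data of size $\ve$ blow up at a time of order $\ve^{-2}\log(1/\ve)$. By a theorem of Li and Yin, both problems have global small solutions if the outer wall is removed. The proof uses two normal modes whose beat is in exact resonance with the reflected characteristics. Its main ingredient is a relative energy estimate, with an almost sharp growth rate, which remains valid up to the singularity.
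\end{abstract}

\section{Introduction}

This paper asks whether the null condition keeps small smooth waves regular when they cannot disperse. The question has a mathematical and a physical side. Mathematically, the global existence theory in several space dimensions combines the null structure with decay in time, and one would like to know what the structure does by itself. Physically, the Chaplygin gas is the model fluid whose sound waves do not steepen into shocks. It is natural to expect that such a gas, slightly disturbed in a closed container, stays smooth. We prove that this can fail, however small and smooth the disturbance is.

For the Cauchy problem in $\mathbb R^3$, the null condition gives global small solutions by Christodoulou \cite{Ch} and Klainerman \cite{Kl}. See \cite{Br,Li} for relativistic membranes and \cite{Go} for symmetric Chaplygin flows. Exterior Dirichlet problems were solved in \cite{KSS,MS}. Li and Yin \cite{LY} treated the Neumann problem outside a convex obstacle, and deduced that the static Chaplygin gas is globally stable there under irrotational perturbations. For long time existence in 2-D exterior domains see \cite{HYY}. Singularities of Chaplygin gases and membranes were constructed in \cite{KWZ,CL}, but they come from large data.

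In confined geometries one expects a slow transfer of energy to high frequencies. The numerical work \cite{BR,Ma} on gravitating waves suggests that it can end in a singularity. Moschidis \cite{Mo} proved such an instability for the Einstein--massless Vlasov system, with data that are small in a scale invariant norm of low regularity. For data that are small in high norms, growth of Sobolev norms is known for the cubic Schr\"odinger equation \cite{CKSTT,Chen}, for a quasilinear Schr\"odinger equation \cite{MM}, for water waves \cite{LMMT}, and for a quasilinear wave equation on Schwarzschild--AdS by Kehle and Moschidis \cite{KM}. These last results do not produce singularities. To our knowledge, blowup from data tending to zero in $C^\infty$ was not known for any conservative wave equation with linearly degenerate characteristics.

Let $\mo=\{x\in\mathbb R^3: a<|x|<1\}$ with $0<a<1$, and let $\boldsymbol\nu$ be the unit normal of $\p\mo$. We first consider the relativistic membrane equation, with time variable $s$:
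\begin{equation}\label{mem}
\begin{cases}
\p_s\big(\Gamma^{-1/2}\p_s\phi\big)-\operatorname{div}\big(\Gamma^{-1/2}\nabla\phi\big)=0,\qquad \Gamma=1-(\p_s\phi)^2+|\nabla\phi|^2>0,\\[1mm]
\p_{\boldsymbol\nu}\phi=0\ \text{ on }\p\mo,\qquad (\phi,\p_s\phi)|_{s=0}=(\phi_0,\phi_1).
\end{cases}
\end{equation}
Its nonlinearity is cubic. It satisfies both the null condition and the ``admissible condition'' of \cite{LY}.

\begin{thm}\label{T1}
There is a sequence $a_n$ with $\pi^2n^2a_n\to1$ such that, for $a=a_n$ and $n$ large, the following holds with a constant $\gamma=\gamma(n)>0$. For each integer $m\ge1$ there are $C,\ve_0>0$ such that for every $0<\ve\le\ve_0$ one can find smooth radial data, compatible to all orders, with
\[
\|\phi_0\|_{C^{m+1}}+\|\phi_1\|_{C^m}\le C\ve,
\]
for which the solution of \eqref{mem} is smooth on $[0,s_*)\times\overline\mo$ and satisfies
\[
|\p\phi|\le C,\qquad \lim_{s\uparrow s_*}\min_{x}\Gamma(s,x)=0,\qquad
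\Big|s_*-\frac{6m+1}{\gamma\ve^{2}}\log\frac1\ve\Big|\le \frac{C}{\ve^{2}}.
\]
In particular, the energy density $\Gamma^{-1/2}(1+|\nabla\phi|^2)$ blows up at time $s_*$.
\end{thm}

We next consider the Euler system of Chaplygin gases, with a constant $P_0>1$:
\begin{equation}\label{gas}
\begin{cases}
\p_t\rho+\operatorname{div}(\rho u)=0,\qquad \p_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P=0,\qquad P=P_0-1/\rho,\\[1mm]
u\cdot\boldsymbol\nu=0\ \text{ on }\p\mo,\qquad (\rho,u)|_{t=0}=(\rho_0,u_0).
\end{cases}
\end{equation}

\begin{thm}\label{T2}
Let $a$ and $\gamma$ be as in Theorem \ref{T1}. For each integer $m\ge1$ there are $C,\ve_0>0$ such that for every $0<\ve\le\ve_0$ one can find smooth spherically symmetric, hence irrotational, data, compatible to all orders, with
\[
\|\rho_0-1\|_{C^m}+\|u_0\|_{C^m}\le C\ve,
\]
for which the solution of \eqref{gas} is smooth on $[0,t_*)\times\overline\mo$ and satisfies
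\[
\rho\ge1-C\ve,\qquad |u|\le1,\qquad \lim_{t\uparrow t_*}\max_x\rho(t,x)=\infty,\qquad
\Big|t_*-\frac{6m+1}{\gamma\ve^{2}}\log\frac1\ve\Big|\le \frac{C}{\ve^{2}}.
\]
\end{thm}

\begin{rem}
The shell does not depend on $m$. So in one fixed container there are blowup data converging to the static state in $C^\infty$. After rescaling, $\mo$ is the exterior of the unit ball cut off by a wall of radius $1/a_n$. Thus the global existence theorems of \cite{LY} can be destroyed by an arbitrarily distant wall.
\end{rem}

\begin{rem}
The pressure in Theorem \ref{T2} stays positive, and the singularity is a concentration of mass. Since the density itself blows up, there is no conflict with Majda's conjecture \cite{Maj} on linearly degenerate systems. The curvature of the walls is essential. For plane waves in a slab the Riemann invariants $u\pm1/\rho$ are transported, and the density of a small solution stays close to $1$.
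\end{rem}

\begin{rem}
The radii $a_n$ are special: they solve the resonance equation \eqref{res}. We do not know whether the theorems hold for other shells, for the ball, or in the connected exterior of a trapping obstacle. The radial data, on the other hand, need no exact tuning. The proof of blowup uses only the $L^\infty$ condition \eqref{data}.
\end{rem}

Let us describe the proof. A radial characteristic bounces between the walls with a period close to $2(1-a)$. We choose $a$ so that two consecutive normal modes beat with exactly this period. If both are excited with amplitude $\ve$, they modulate the propagation speed at order $\ve^2$. For a suitable ratio of their amplitudes, one characteristic is locked to the beat and attracts its neighbours at the rate $\gamma\ve^2$. A pulse riding on it is compressed, and its height grows like $e^{\gamma\ve^2s}$. We start with height $\ve^N$, where $N=6m+1$, and width $\ve^6$, and we follow the pulse until its height is of order one.

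The difficulty is that errors are amplified by the same mechanism. A Gronwall estimate with an unspecified constant loses a factor $\ve^{-CN}$ and is useless. Moreover, the derivatives of the solution become very large. We therefore work only with a relative energy. We prove that it grows at a rate at most $\frac32\gamma\ve^2$, even when the pulse is no longer small. Any rate below $2\gamma\ve^2$ would suffice: the height of the pulse then obeys a scalar ordinary differential equation along each characteristic, up to a negligible error.

Several ideas come from earlier work. The concentration of linear waves on an attracting characteristic is well known for cavities with a periodically moving wall \cite{Co,LP}. In \cite{MM,LMMT}, the excited low modes of a quasilinear equation create a resonant transport term which drives the high frequencies. The link between membranes and Chaplygin gases is due to Bordemann and Hoppe \cite{BH}. We also use approximate solutions of high order as in \cite{Gr}, and a relative energy in the spirit of \cite{Da}.

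The paper is arranged as follows. In Sect.~\ref{S2} we diagonalize \eqref{mem} and choose the shell. In Sect.~\ref{S3} we construct the approximate solution and the data. Sect.~\ref{S4} contains the energy estimates and Sect.~\ref{S5} the pointwise estimates. Theorems \ref{T1} and \ref{T2} are proved in Sect.~\ref{S6} and Sect.~\ref{S7}.

The following notations are used throughout.

$\bullet$ $r=|x|$, $d=1-a$ and $\Omega=\pi/d$.

$\bullet$ Once $n$ has been fixed in Lemma \ref{lock}, the constants in $\lesssim$ and $O(\cdot)$ may depend on $n$ and $m$, but not on $\ve$. The parameter $\ve$ is always sufficiently small.

$\bullet$ $\T=\mathbb R/2d\mathbb Z$ is identified with $[-d,d]$. For $y\in\T$ we put $r=a+|y|$, $k=(\operatorname{sgn}y)/r$ and $f^\dg(y)=f(-y)$.

$\bullet$ $\langle f,g\rangle=\int_\T f\bar g\,r^2dy$, and $\|\cdot\|$ is the corresponding norm.

\section{Preliminaries}\label{S2}

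\subsection{A diagonal system}

For a radial function $\phi$ with $\Gamma>0$, define $\mu,\xi\in(-\frac\pi2,\frac\pi2)$ by $\tan\mu=\Gamma^{-1/2}\phi_s$ and $\tan\xi=\phi_r$. Then
\begin{equation}\label{phi}
\phi_s=\frac{\sin\mu}{\cos\xi},\qquad \phi_r=\tan\xi,\qquad \Gamma=\frac{\cos^2\mu}{\cos^2\xi},
\end{equation}
and \eqref{mem} is equivalent to
\[
\p_s(r^2\tan\mu)=\p_r\Big(r^2\frac{\sin\xi}{\cos\mu}\Big),\qquad \p_s\tan\xi=\p_r\Big(\frac{\sin\mu}{\cos\xi}\Big),\qquad \xi|_{r=a,1}=0.
\]
In terms of $\alpha=\mu+\xi$ and $\beta=\mu-\xi$, this reads
\begin{equation}\label{ab}
\alpha_s-\cos\beta\,\alpha_r=\beta_s+\cos\alpha\,\beta_r=\frac{\sin\alpha-\sin\beta}{r},\qquad \alpha=\beta\ \text{ at }r=a,1.
\end{equation}
Energy conservation takes the form $\p_s\big(r^2/(\cos\mu\cos\xi)\big)=\p_r(r^2\tan\mu\tan\xi)$. Hence the coordinate
\[
\sigma=\int_a^r\frac{2r'^2\,dr'}{\cos\alpha+\cos\beta}
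\]
ranges over a fixed interval $[0,\bar\sigma]$. In the coordinates $(s,\sigma)$, system \eqref{ab} becomes
\begin{equation}\label{sig}
\alpha_s-r^2\alpha_\sigma=\beta_s+r^2\beta_\sigma=\frac{\sin\alpha-\sin\beta}{r},\qquad
r_s=\frac{\cos\alpha-\cos\beta}2,\qquad r^2r_\sigma=\frac{\cos\alpha+\cos\beta}2,
\end{equation}
with $\alpha=\beta$ at $\sigma=0,\bar\sigma$. This system makes sense for all values of the angles.

\begin{lem}\label{glob}{\bf (Smoothness in the energy coordinate)}
Let the data of \eqref{ab} be smooth, compatible to all orders, and $O(\ve)$ in $L^\infty$. Then \eqref{sig} has a smooth solution for all $s\in\mathbb R$, and
\begin{equation}\label{en}
\int_0^{\bar\sigma}(2-\cos\alpha-\cos\beta)\,d\sigma\lesssim\ve^2,\qquad r^3=a^3+3\sigma+O(\ve^2).
\end{equation}
It gives a smooth solution of \eqref{mem} as long as $|\alpha\pm\beta|<\pi$.
\end{lem}

\begin{proof}
The evolution equations in \eqref{sig} form a diagonal hyperbolic system for $(\alpha,\beta,r)$, with speeds $\mp r^2$ and $0$. The method of characteristics \cite{LiYu} gives a smooth solution, which continues as long as its $C^1$ norm and $1/r$ stay bounded.

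The function $f=r^2r_\sigma-\frac12(\cos\alpha+\cos\beta)$ satisfies $f_s=r^{-1}(\cos\alpha-\cos\beta)f$. So the last equation of \eqref{sig} persists. Since $r$ is constant at both ends, the integral in \eqref{en} is the constant $2\bar\sigma-\frac23(1-a^3)$. Integrating $r^2r_\sigma$ now gives \eqref{en}. Thus $r$, $1/r$, $r_s$ and $r_\sigma$ are bounded.

It follows that $\alpha,\beta$ grow at most linearly. Also $\alpha_\sigma,\beta_\sigma$ solve linear transport equations with bounded coefficients and sources, and $\alpha_\sigma=-\beta_\sigma$ at the ends. So the $C^1$ norm stays finite. Finally, $|\alpha\pm\beta|<\pi$ implies $r_\sigma>0$, and then \eqref{phi} defines $\phi$ up to a constant.
\end{proof}

While $|\alpha\pm\beta|<\pi$, it is convenient to unfold the reflections. Define a continuous function $U$ on $\T$ by $U=\beta$ for $y\ge0$ and $U=\alpha$ for $y\le0$. Then \eqref{ab} is the single equation
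\begin{equation}\label{U}
DU=k(\sin U^\dg-\sin U),\qquad D=\p_s+\cos U^\dg\,\p_y.
\end{equation}
Extend $\sigma$ as an odd function of $y$, with values in $\mathbb R/2\bar\sigma\mathbb Z$. Integrals in $d\sigma$ are from now on over this circle, and they are invariant under $\dg$. The characteristics $\dot y=\cos U^\dg$ are the curves $\dot\sigma=r^2$. For a Lipschitz function $F$ we write
\begin{equation}\label{div}
D^\sharp F:=\p_sF|_{\sigma}+\p_\sigma(r^2F)=DF+k(\cos U+\cos U^\dg)F,\qquad\text{so that}\quad \frac d{ds}\int F\,d\sigma=\int D^\sharp F\,d\sigma.
\end{equation}
Expanding \eqref{U} gives $U_s=\A U+\C(U)+\cdots$, where the omitted terms have odd degree at least five and
\[
\A U=-U_y+k(U^\dg-U),\qquad \C(U)=\tfrac12(U^\dg)^2U_y+\tfrac k6\big(U^3-(U^\dg)^3\big).
\]

\subsection{Normal modes and the choice of the shell}

The operator $\A$, with domain $H^1(\T)$, is skew-adjoint for $\langle\cdot,\cdot\rangle$ and has compact resolvent. Put
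\[
\delta(\lambda)=\arctan\frac1\lambda+\arctan(a\lambda)=\arctan\frac{\lambda^{-1}+a\lambda}{d}\in\Big(0,\frac\pi2\Big),\qquad\lambda>0.
\]
The function $d\lambda+\delta(\lambda)$ increases strictly from $\pi/2$ to $\infty$. For $j\ge1$ define $\lambda_j$ and $\delta_j=\delta(\lambda_j)$ by
\begin{equation}\label{lam}
d\lambda_j=(j+\tfrac12)\pi-\delta_j,
\end{equation}
and set
\[
e_j=\frac{\sin\big(\lambda_j(r-a)+\arctan(a\lambda_j)\big)}{\lambda_jr},\qquad \zeta_j=e_j+\frac i{\lambda_j}\p_ye_j.
\]
Let also $\lambda_0=0$, $\zeta_0=1$, $\lambda_{-j}=-\lambda_j$ and $\zeta_{-j}=\bar\zeta_j=\zeta_j^\dg$.

\begin{lem}\label{spec}
The functions $\zeta_j$, $j\in\mathbb Z$, form an orthogonal basis, and $\A\zeta_j=i\lambda_j\zeta_j$. Moreover $|\zeta_j|\le C\min\{1,(\lambda_jr)^{-1}\}$ for $j\ge1$, with an absolute constant $C$.
\end{lem}

\begin{proof}
Let $e$ and $o$ be the even and odd parts of an eigenfunction with eigenvalue $i\lambda$. Then $i\lambda o=-e_y$ and $i\lambda e=-o_y-2ko$, and $o$ vanishes at $y=0,d$. If $\lambda=0$, the eigenfunction is constant. Otherwise $e$ solves $e_{rr}+2e_r/r+\lambda^2e=0$ with Neumann conditions. This leads to \eqref{lam} and to the formula for $e_j$. The equation for $e_j$ shows that $|\zeta_j|$ is nonincreasing in $r$, and $|\zeta_j|\le1$ at $r=a$. For $\lambda_jr\ge1$ the bound is clear from the formula.
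\end{proof}

By \eqref{lam}, the continuous function $a\lambda_n\lambda_{n+1}$ of $a$ tends to $0$ as $a\to0$ and to $\infty$ as $a\to1$. We choose $a=a_n$ so that
\begin{equation}\label{res}
a\lambda_n\lambda_{n+1}=1.
\end{equation}
Since $\lambda_j>j\pi$, we have $a\le(n\pi)^{-2}$. Hence $\lambda_n\sim\lambda_{n+1}\sim n\pi$ and $a_n\sim(n\pi)^{-2}$ as $n\to\infty$.

The function $\delta(\lambda)$ decreases strictly up to $a^{-1/2}\in(\lambda_n,\lambda_{n+1})$ and increases strictly afterwards. By \eqref{res} it takes the same value $\delta_*$ at $\lambda_n$ and $\lambda_{n+1}$. Therefore
\begin{equation}\label{del}
\lambda_{n+1}-\lambda_n=\Omega,\qquad \delta_*\sim2/\lambda_n,\qquad \delta_j>\delta_*\quad\text{for }j\ne n,n+1.
\end{equation}
Put $\omega=(\lambda_n,\lambda_{n+1})$, $\mathcal B=\{\pm n,\pm(n+1)\}$ and $\Lambda=\{l\in\mathbb Z^2:|l_1|+|l_2|\in\{0,2\}\}$. Define $\iota(\pm n)=(\pm1,0)$ and $\iota(\pm(n+1))=(0,\pm1)$, so that $\lambda_j=\iota(j)\cdot\omega$ for $j\in\mathcal B$.

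\begin{lem}\label{nonres}{\bf (Absence of other resonances)} Let $n$ be large.

{\rm(i)} If $|l_1|+|l_2|\le2$ and $l\cdot\omega\in\Omega\mathbb Z$, then $l=0$ or $l=\pm(-1,1)$.

{\rm(ii)} If $j,j'\in\mathbb Z$, $l\in\Lambda\setminus\{0\}$ and $\lambda_j-\lambda_{j'}=l\cdot\omega$, then $j,j'\in\mathcal B$ and $l=\iota(j)-\iota(j')$.
\end{lem}

\begin{proof}
Let $\omega_+$ denote any of $2\lambda_n$, $\lambda_n+\lambda_{n+1}$, $2\lambda_{n+1}$. Modulo $\pi$ we have $d\lambda_n\equiv d\lambda_{n+1}\equiv\frac\pi2-\delta_*$ and $d\omega_+\equiv-2\delta_*$. Also $0<\delta_*<\frac\pi4$. This gives (i).

In (ii), the right side is $\pm\Omega$ or $\pm\omega_+$. Up to sign and relabelling, the left side is $\lambda_j$, or $\lambda_j+\lambda_{j'}$, or $\lambda_j-\lambda_{j'}>0$, with $j,j'\ge1$. The first two exceed $\Omega$. If $\lambda_j-\lambda_{j'}=\Omega$, then \eqref{lam} gives $\delta_j=\delta_{j'}$ and $j=j'+1$, so $j'=n$.

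The equality $\lambda_j=\omega_+$ would give $\delta_j\equiv\frac\pi2+2\delta_*$ modulo $\pi$, which is impossible. If $\lambda_j+\lambda_{j'}=\omega_+$, then $\delta_j+\delta_{j'}=2\delta_*$, and $j,j'\in\{n,n+1\}$ by \eqref{del}. If $\lambda_j-\lambda_{j'}=\omega_+$, then
\[
2\delta_*=\delta_j-\delta_{j'}<a(\lambda_j-\lambda_{j'})\le2a\lambda_{n+1}=2/\lambda_n,
\]
which contradicts \eqref{del}. So the indices lie in $\mathcal B$. The formula for $l$ follows because $l\mapsto l\cdot\omega$ is injective on $\Lambda$.
\end{proof}

\section{Approximate solutions and initial data}\label{S3}

Let $\mathcal P$ be the class of real functions $F(\theta,\tau,y)$ that are trigonometric polynomials in $\theta\in(\mathbb R/2\pi\mathbb Z)^2$ and polynomials in $\tau$, with coefficients smooth on $[-d,0]$ and on $[0,d]$. Let $\mathcal P_c$ consist of those that are continuous on $\T$. The \emph{frequencies} of $F$ are the $l\in\mathbb Z^2$ for which $e^{il\cdot\theta}$ occurs in $F$. The words \emph{even} and \emph{odd} for such functions refer to the map $(\theta,y)\mapsto(-\theta,-y)$. We write $\la F,H\ra$ for the mean of $\langle F,H\rangle$ over $\theta$, and we set
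\[
\D=\omega\cdot\p_\theta-\A,\qquad X=\omega\cdot\p_\theta+\p_y,\qquad \psi=\theta_2-\theta_1-\Omega y.
\]
By \eqref{del}, $Xe^{i\psi}=0$.

The kernel of $\D$ is spanned by the functions $e^{il\cdot\theta}\zeta_j$ with $l\cdot\omega=\lambda_j$. Let $\Pi$ be the orthogonal projection onto it. By the Fredholm alternative, applied to each frequency, $\D H=F\in\mathcal P$ has a solution $H\in\mathcal P_c$ if and only if $\Pi F=0$. The kernel contains
\[
\chi_1=\Re(\zeta_ne^{i\theta_1}),\qquad \chi_2=\Re(\zeta_{n+1}e^{i\theta_2}),\qquad \tilde\chi_j=\p_{\theta_j}\chi_j.
\]
The $\chi_j$ are even and the $\tilde\chi_j$ are odd. Lemma \ref{nonres}(ii) implies:
\begin{equation}\label{block}
\text{if all frequencies of $F$ satisfy $|l_1|+|l_2|\in\{1,3\}$, then }\Pi F\in\operatorname{span}\{\chi_1,\chi_2,\tilde\chi_1,\tilde\chi_2\}.
\end{equation}
Indeed, such an $l$ is $l'+\iota(j')$ with $l'\in\Lambda$ and $j'\in\mathcal B$. So $l\cdot\omega=\lambda_j$ forces $j\in\mathcal B$ and $l=\iota(j)$.

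\subsection{The two-mode wave}

For $A>0$ put $V_0=\chi_1+A\chi_2$ and
\[
b=\tfrac k2\big(V_0^2-(V_0^\dg)^2\big),\qquad w=\tfrac14\big(V_0^2+(V_0^\dg)^2\big),\qquad c=V_0^\dg\p_yV_0-\tfrac k2(V_0^\dg)^2.
\]
The functions $b$ and $c$ are odd. From $\D V_0=0$ we get $XV_0=k(V_0^\dg-V_0)$ and $XV_0^\dg=XV_0+2\p_yV_0^\dg$. Substitution then gives
\begin{align}
Xw&=V_0^\dg\p_yV_0^\dg-b,\label{id1}\\
\C(V_0)&=-\tfrac12\A\big(V_0(V_0^\dg)^2\big)-\tfrac1{12}\D\big(V_0^3+3V_0(V_0^\dg)^2\big).\label{id2}
\end{align}

\begin{lem}\label{lock}{\bf (Locking)}
For large $n$ there are $A\in(\frac12,2)$, $\kappa\in\mathbb R^2$, $\gamma>0$ and $\tau$-independent $g_1,g_2,g_3\in\mathcal P_c$ such that
\begin{gather}
\Pi\big(\C(V_0)-\kappa\cdot\p_\theta V_0\big)=0,\label{L1}\\
\kappa_2-\kappa_1+\tfrac\Omega2(V_0^\dg)^2=\gamma\cos\psi+Xg_1,\label{L2}\\
b=\gamma\sin\psi+Xg_2,\qquad \tfrac krV_0=Xg_3.\label{L3}
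\end{gather}
The function $g_2$ is even and has its frequencies in $\Lambda$.
\end{lem}

\begin{proof}
By \eqref{block}, condition \eqref{L1} only concerns the components along $e^{i\theta_1}\zeta_n$ and $e^{i\theta_2}\zeta_{n+1}$. The coefficient of $e^{i\theta_1}$ in $V_0(V_0^\dg)^2$ is
\[
f=\tfrac14\zeta_n\big(|\zeta_n|^2+A^2|\zeta_{n+1}|^2\big)+\tfrac18\bar\zeta_n^{\,3}+\tfrac12A^2\bar\zeta_n\Re\zeta_{n+1}^2.
\]
By \eqref{id2}, the first condition is $\kappa_1=-\lambda_n\langle f,\zeta_n\rangle/\|\zeta_n\|^2$. Since $\zeta_j^\dg=\bar\zeta_j$, this is the real number
\[
\kappa_1=-\frac{\lambda_n}{4\|\zeta_n\|^2}\int_\T\Big[|\zeta_n|^4+\tfrac12\Re\zeta_n^4+A^2\big(|\zeta_n\zeta_{n+1}|^2+2\Re\zeta_n^2\,\Re\zeta_{n+1}^2\big)\Big]r^2dy.
\]
The second condition gives the same formula for $\kappa_2$, with $n,n+1$ exchanged and the weights $1,A^2$ exchanged.

Let $n\to\infty$ and $j\in\{n,n+1\}$. For fixed $y\neq0$ we have $\lambda_jr|\zeta_j|\to1$. For fixed $z>0$,
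\[
\zeta_j(z/\lambda_n)\to Z(z):=\frac{\sin z}z+i\Big(\frac{\sin z}z\Big)'.
\]
The bound in Lemma \ref{spec} justifies dominated convergence. We obtain $\lambda_j^2\|\zeta_j\|^2\to2$. Since $|Z|^4+2(\Re Z^2)^2=2|Z|^4+\Re Z^4$, we also obtain
\begin{equation}\label{kap}
\kappa_1\to-K(1+2A^2),\qquad\kappa_2\to-K(2+A^2),\qquad K=\frac14\int_0^\infty\big(|Z|^4+\tfrac12\Re Z^4\big)z^2dz>0.
\end{equation}

The equation $(il\cdot\omega+\p_y)g=F(y)$ has a periodic solution if $l\cdot\omega\notin\Omega\mathbb Z$. Otherwise it has one exactly when $\int_\T Fe^{il\cdot\omega y}dy=0$. By Lemma \ref{nonres}(i), $g_3$ therefore exists, and
\[
\tfrac\Omega2(V_0^\dg)^2=h+\gamma\cos\psi+Xg_1,
\]
where $g_1$ has its frequencies in $\Lambda$ and
\[
h=\frac\Omega{8d}\int_\T\big(|\zeta_n|^2+A^2|\zeta_{n+1}|^2\big)dy,\qquad
\gamma=\frac{\Omega A}{4d}\int_\T\zeta_n\bar\zeta_{n+1}e^{i\Omega y}dy\in\mathbb R.
\]
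By dominated convergence again, $h\to0$ and $\lambda_n\gamma/A\to\frac\pi2\int_0^\infty|Z|^2dz$. So $\gamma>0$ for large $n$. By \eqref{kap}, $\kappa_2-\kappa_1+h\to K(A^2-1)$. Hence for large $n$ this continuous function of $A$ has a zero in $(\frac12,2)$. This proves \eqref{L2}.

Equation \eqref{L2} shows that $\p_yg_1\in\mathcal P_c$. Differentiate \eqref{L2} in $y$ and use \eqref{id1}. This gives the first equation in \eqref{L3}, with $g_2=\Omega^{-1}\p_yg_1-w$. Since $b-\gamma\sin\psi$ is odd, we may replace $g_2$ by its even part.
\end{proof}

From now on $n,A,\kappa,\gamma$ and $m$ are fixed. We set
\[
N=6m+1,\qquad \bar s=\frac{N+1}{\gamma\ve^2}\log\frac1\ve.
\]
Functions in $\mathcal P$ are regarded as functions of $(s,y)$ through $\theta=(\omega+\ve^2\kappa)s$ and $\tau=\ve^2s$.

\subsection{Higher order terms and the data}

\begin{lem}\label{app}
There is a function $V(s,y)$, continuous in $y$ and smooth on each half of $\T$, such that for $|s|\le\bar s$
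\[
V=\ve V_0+O(\ve^{5/2}),\qquad \mathcal R:=V_s+\cos V^\dg\,V_y-k(\sin V^\dg-\sin V)=O(\ve^{N+6}).
\]
Both bounds hold for all derivatives, on each half of $\T$.
\end{lem}

\begin{proof}
We seek $V=\sum_{j=0}^J\ve^{2j+1}V_j$ with $V_j\in\mathcal P_c$. Comparing powers of $\ve$ gives
\begin{equation}\label{hier}
\D V_1=\C(V_0)-\kappa\cdot\p_\theta V_0,\qquad \D V_{j+1}=F_j-\mathcal MV_j\quad(j\ge1).
\end{equation}
Here $\mathcal M=\p_\tau+\kappa\cdot\p_\theta-\C'(V_0)$, and $F_j\in\mathcal P$ depends only on $V_0,\dots,V_{j-1}$. The first equation is solvable by \eqref{L1}.

Suppose $V_j$ has been found. We may add to it any $H\in\mathcal P_c$ with $\D H=0$. The next equation becomes solvable if
\begin{equation}\label{ode}
\Pi\mathcal MH=\Pi(F_j-\mathcal MV_j).
\end{equation}
The coefficients of $\C'(V_0)$ have frequencies in $\Lambda$. By Lemma \ref{nonres}(ii), the operator $\Pi\C'(V_0)$ maps a kernel element $e^{il\cdot\theta}\zeta_{j'}$ with $j'\notin\mathcal B$ to a multiple of itself. For $l\cdot\omega=0$, it also preserves the span of the four functions $e^{i(l+\iota(j'))\cdot\theta}\zeta_{j'}$, $j'\in\mathcal B$. So \eqref{ode} is a finite system of linear ordinary differential equations in $\tau$, with constant coefficients and a polynomial right side. Such a system always has a polynomial solution, and we take its real part.

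Thus all $V_j$ can be constructed. Since $|\tau|\lesssim\log(1/\ve)$, the bounds follow for large $J$.
\end{proof}

Fix $\varphi\in C_0^\infty(-1,1)$ with $0\le\varphi\le\varphi(0)=1$.

\begin{lem}\label{dat}
There are smooth data for \eqref{ab}, compatible to all orders and $O(\ve)$ in $C^m$, such that
\begin{equation}\label{data}
\big\|U(0,y)-V(0,y)-\ve^N\varphi\big(\ve^{-6}(y+d/2)\big)\big\|_{L^\infty}\le\ve^{N+3}.
\end{equation}
\end{lem}

\begin{proof}
For small angles, \eqref{ab} is also hyperbolic with $r$ as the evolution variable. Solve it in this direction from each wall, taking for both $\alpha$ and $\beta$ the boundary value of $V$ on $|s|\le2$. We obtain smooth exact solutions for $|s|\le1$, within distance $d/4$ of the walls. They satisfy the boundary condition. By the standard stability estimate, they differ from $V$ by $O(\ve^{N+6})$ in $C^m$.

At $s=0$, glue them to $V$ with fixed cutoff functions that equal $1$ near the walls. The resulting data are compatible to all orders. Then add the pulse in \eqref{data}. It is supported away from the walls, and its $C^m$ norm is $O(\ve^{N-6m})=O(\ve)$.
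\end{proof}

\section{Relative energy estimates}\label{S4}

Consider the solution of Lemma \ref{glob} with the data of Lemma \ref{dat}. Put
\[
p=U-V,\qquad q=p^\dg,\qquad G=1-\cos p,\qquad E(s)=\ve^{2N+6}+\int G\,d\sigma.
\]
By \eqref{data}, $E(0)\lesssim\ve^{2N+6}$. In this section and the next, we assume that $0<s_1\le\bar s$ and that on $[0,s_1)$
\begin{equation}\label{boot}
-\frac\pi8<\alpha,\beta<\frac{3\pi}4,\qquad \alpha+\beta<\pi,\qquad E<\ve^6.
\end{equation}
Then $|\alpha\pm\beta|<\pi$, so \eqref{U} is valid. Also $|p|\le4\pi/5$, so $G$, $p^2$ and $\sin^2p$ are comparable. The function $p$ is not assumed to be small, and no bound on its derivatives is used.

Subtracting the equations for $U$ and $V$ gives
\begin{equation}\label{p}
Dp=k(\sin U^\dg-\sin V^\dg)-k(\sin U-\sin V)-(\cos U^\dg-\cos V^\dg)V_y-\mathcal R.
\end{equation}
We shall use the identities
\begin{equation}\label{trig}
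\sin U-\sin V=\cos V\sin p-G\sin V,\qquad \cos U-\cos V=-\sin V\sin p-G\cos V.
\end{equation}
For a $\tau$-independent $g\in\mathcal P_c$ we also have
\begin{equation}\label{Dg}
Dg=Xg+O(\ve^2+|q|).
\end{equation}

\subsection{Basic identities and interaction estimates}

\begin{lem}
Let $\mathcal E=\ve^3(p^2+q^2+\ve^{2N+6})+p^2|q|+|p|q^2$. Then
\begin{equation}\label{G}
D^\sharp G=\ve^2bG+(k+\ve^2c)\sin p\sin q+O(\mathcal E).
\end{equation}
If $\chi(s,y)$ is bounded and Lipschitz, uniformly in $\ve$, then
\begin{equation}\label{lin}
\begin{aligned}
D^\sharp(\chi\sin p)={}&\big(\chi_s+\cos V^\dg(\chi_y+k\chi)\big)\sin p+\big(k\cos V^\dg+V_y\sin V^\dg\big)\chi\sin q\\
&+O(p^2+q^2+\ve^{N+6}).
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
From \eqref{trig} and $\sin^2p=G(1+\cos p)$ we get the exact cancellation
\[
\sin p\,(\sin U-\sin V)-G\cos U=G\cos V.
\]
Together with \eqref{div} and \eqref{p}, it yields
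\[
D^\sharp G=k(\cos U^\dg-\cos V)G+\sin p\,\big[k(\sin U^\dg-\sin V^\dg)-(\cos U^\dg-\cos V^\dg)V_y-\mathcal R\big].
\]
No term of degree higher than two in $p$ alone remains, apart from $G$ itself. By the reflected form of \eqref{trig}, the right side equals
\[
k(\cos V^\dg-\cos V)G+(k\cos V^\dg+V_y\sin V^\dg)\sin p\sin q+O\big(p^2|q|+|p|q^2+|\mathcal Rp|\big).
\]
Lemma \ref{app} now gives \eqref{G}. Formula \eqref{lin} follows from \eqref{div}, \eqref{p} and \eqref{trig} by keeping the terms that are linear in $\sin p$ and $\sin q$.
\end{proof}

\begin{lem}\label{flux}{\bf (Interaction estimates)}
Fix $T\ge1$, and let $s_0\in[0,s_1)$ and $J=[s_0,s_0+T]\cap[0,s_1)$. With constants depending on $T$,
\begin{gather}
\int_Jq^2\,ds\lesssim E(s_0)\quad\text{along every characteristic},\label{f1}\\
\int_J\!\int p^2q^2\,d\sigma ds\lesssim E(s_0)^2,\qquad \int_J\!\int\mathcal E\,d\sigma ds\lesssim\ve^3E(s_0),\label{f2}\\
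E(s)=(1+O(\ve^2))E(s_0)\quad\text{for }s\in J.\label{f3}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{G}, $|E'|\lesssim E$. So $E$ is comparable to $E(s_0)$ on $J$. Reflecting \eqref{G} gives, in the coordinates $(s,\sigma)$,
\[
\p_sG^\dg-\p_\sigma(r^2G^\dg)=O(p^2+q^2+\ve^{2N+6}).
\]
Lift a characteristic to a curve $\sigma_0(s)$ in $\mathbb R$. Choose a curve $\sigma_1(s)$ with $\dot\sigma_1=-r^2$ and $0<\sigma_1-\sigma_0\lesssim1$ on $J$. Then
\[
\frac d{ds}\int_{\sigma_0}^{\sigma_1}G^\dg d\sigma=-2r^2G^\dg\big|_{\sigma=\sigma_0}+O(E),
\]
which proves \eqref{f1}.

By \eqref{p} and \eqref{f1}, $\sup_Jp^2\lesssim p(s_0)^2+E(s_0)$ along each characteristic. The flow of $\dot\sigma=r^2$ has bounded Jacobian on $J$, because $\p_\sigma(r^2)$ is bounded. Integrating first along the characteristics gives the first bound in \eqref{f2}. By the Cauchy--Schwarz inequality, $\int_J\int(p^2|q|+|p|q^2)\lesssim E(s_0)^{3/2}$. The second bound follows, since $E<\ve^6$. Finally $\int k\sin p\sin q\,d\sigma=0$, because $k^\dg=-k$. So \eqref{G} and \eqref{f2} imply \eqref{f3}.
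\end{proof}

\subsection{The resonant terms}

We first show that the amplitudes of the two excited modes are almost unaffected by $p$.

\begin{lem}\label{act}
There are $\tau$-independent $H_1,H_2\in\mathcal P_c$ such that the quantities
\[
I_j(s)=\int(\chi_j-\ve^2H_j)\sin p\,d\sigma,\qquad I=(I_1,I_2),
\]
satisfy $|I|\lesssim E^{1/2}$ and $|I'|\lesssim\ve^3E^{1/2}$.
\end{lem}

\begin{proof}
Let $\chi\in\mathcal P_c$ be independent of $\tau$. Integrate \eqref{lin} and reflect the term containing $\sin q$. Since $E+\ve^{N+6}\lesssim\ve^3E^{1/2}$, we get
\[
\frac d{ds}\int\chi\sin p\,d\sigma=\int(\D\chi+\ve^2\mathcal L\chi)\sin p\,d\sigma+O(\ve^3E^{1/2}),
\]
where
\[
\mathcal L\chi=\kappa\cdot\p_\theta\chi-\tfrac12(V_0^\dg)^2(\chi_y+k\chi)+(c\chi)^\dg.
\]
It therefore suffices to solve $\D H_j=\mathcal L\chi_j$. By \eqref{block}, we must check that $\mathcal L\chi_j$ is orthogonal to $\chi_1,\chi_2$ and to $\p_{\theta_1}V_0,\p_{\theta_2}V_0$. The first two conditions hold because $\mathcal L\chi_j$ is odd.

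We have $\C'(V_0)f=\frac12(V_0^\dg)^2f_y+\frac k2V_0^2f+cf^\dg$. Integration by parts and \eqref{id1} give
\[
\mathcal L\chi_j=\kappa\cdot\p_\theta\chi_j+\C'(V_0)^*\chi_j+\chi_jXw.
\]
Since $w^\dg=w$, the last term is $\D(w\chi_j)$, which is orthogonal to the kernel of $\D$. Hence, by \eqref{hier},
\[
\la\mathcal L\chi_j,\p_{\theta_{j'}}V_0\ra=\la\chi_j,\p_{\theta_{j'}}\big(\C(V_0)-\kappa\cdot\p_\theta V_0\big)\ra=\la\chi_j,\D\p_{\theta_{j'}}V_1\ra=0.\qedhere
\]
\end{proof}

Next we average the term that couples $p$ and $q$. Set $B=c-kg_2$. This function is odd and has its frequencies in $\Lambda$.

We use the div--curl lemma \cite{Mu,Ta} in the following form. Suppose that $P_j\rightharpoonup P$ and $Q_j\rightharpoonup Q$ in $L^2((0,T)\times\T)$, and that $(\p_s+\p_y)P_j$ and $(\p_s-\p_y)Q_j$ are precompact in $H^{-1}_{\rm loc}$. Then $P_jQ_j\to PQ$ in distributions. If $P_jQ_j$ is also bounded in $L^2$, the convergence holds weakly in $L^2$.

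\begin{lem}\label{avg}{\bf (Averaging)}
There is $C_0>0$ with the following property. For each $\eta>0$ there is $T\ge1$ such that, for small $\ve$ and all $[s_0,s_0+T]\subset[0,s_1)$,
\begin{equation}\label{av}
\Big|\frac1T\int_{s_0}^{s_0+T}\!\!\int B\sin p\sin q\,d\sigma ds\Big|\le\eta E(s_0)+C_0|I(s_0)|E(s_0)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
{\bf Step 1. Linear waves.} For real $W_0$ with $\|W_0\|\le2$, let $W=e^{s\A}W_0$ and
\[
Q_T(\theta,W_0)=\frac1T\int_0^T\!\!\int_\T B(\theta+\omega s,y)\,WW^\dg\,r^2dyds.
\]
The function $(\p_s+\p_y)W=k(W^\dg-W)$ is bounded in $L^2$. Hence $|W(s,y)|\le f(y-s)$ for $0\le s\le1$, with $\|f\|\lesssim1$. So $WW^\dg$ is bounded in $L^2((0,1)\times\T)$. By the div--curl lemma, $Q_1$ is jointly continuous in $(\theta,W_0)$ when $W_0$ carries the weak topology.

Let $\pi_J$ be the projection onto the modes $|j|\le J$. By weak compactness of the ball, $Q_1(\theta,W_0)-Q_1(\theta,\pi_JW_0)\to0$ uniformly as $J\to\infty$. For integers $T$,
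\[
Q_T(\theta,W_0)=\frac1T\sum_{j=0}^{T-1}Q_1(\theta+j\omega,e^{j\A}W_0),
\]
and the unitary group $e^{s\A}$ commutes with $\pi_J$. So the same convergence holds for $Q_T$, uniformly in $T$.

Fix $J>n$ and expand $Q_T(\theta,\pi_JW_0)$ in the frequencies $l$ of $B$ and in the modes $j,j'$. As $T\to\infty$, only the terms with $l\cdot\omega+\lambda_j+\lambda_{j'}=0$ survive, uniformly in $(\theta,W_0)$. The frequency $l=0$ contributes nothing, since its coefficient is odd in $y$ and $WW^\dg$ is even in $y$. For $l\neq0$, Lemma \ref{nonres}(ii) leaves only $j,j'\in\mathcal B$ with $l+\iota(j)+\iota(j')=0$. The limit is therefore
\[
\la B,W_{\mathcal B}W_{\mathcal B}^\dg\ra,\qquad W_{\mathcal B}=\sum_{j=1,2}(x_j\chi_j+\tilde x_j\tilde\chi_j),
\]
where $x_j,\tilde x_j$ are the coordinates of $W_0$ along the orthogonal vectors $\chi_j(\theta),\tilde\chi_j(\theta)$. If $x_1=x_2=0$, then $W_{\mathcal B}W_{\mathcal B}^\dg$ is even, and the limit vanishes because $B$ is odd. Thus the limit is $O(|x_1|+|x_2|)$. We conclude that there is $C_0$ such that for each $\eta$, and a sufficiently large integer $T$,
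\begin{equation}\label{free}
|Q_T(\theta,W_0)|\le\frac\eta2+C_0\Big(\sum_{j=1,2}\langle W_0,\chi_j(\theta)\rangle^2\Big)^{1/2}.
\end{equation}

{\bf Step 2. The nonlinear solution.} Fix this $T$. Suppose that \eqref{av} fails along a sequence $\ve\to0$, with $s_0$ depending on $\ve$. We may assume that $\theta(s_0)\to\theta^0$. Define a time-independent coordinate $z\in\T$ by
\[
\sigma=\varrho\int_0^zr(z')^2dz',\qquad \varrho=\frac{3\bar\sigma}{1-a^3}=1+O(\ve^2).
\]
By \eqref{en}, $y=z+O(\ve^2)$. Also $y$ and $z$ have the same sign.

Let $P(s,z)=E(s_0)^{-1/2}\sin p$, evaluated at time $s_0+s$. Then $P$ is bounded in $L^\infty(0,T;L^2)$, and $\|P(0)\|\le2$. By \eqref{f2}, $PP^\dg$ is bounded in $L^2$. Formula \eqref{lin} with $\chi=1$ gives
\[
\p_s\big(r(z)^2P\big)+\varrho^{-1}\p_z\big(r(y)^2P\big)=r(z)^2k(z)(P+P^\dg)+\mathcal R_1.
\]
Here $\mathcal R_1$ is bounded in $L^2$, because $p^2\lesssim|p|$. It tends to $0$ in $L^1$, because $E<\ve^6$. Since $\varrho^{-1}r(y)^2-r(z)^2\to0$ uniformly, $(\p_s+\p_z)(r(z)^2P)$ is precompact in $H^{-1}_{\rm loc}$.

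Pass to a subsequence with $P(0)\rightharpoonup W_0$ and $P\rightharpoonup W$. The limit equation is $W_s=\A W$, so $W=e^{s\A}W_0$. The div--curl lemma gives $PP^\dg\rightharpoonup WW^\dg$ in $L^2$. Hence the left side of \eqref{av}, divided by $E(s_0)$, tends to $|Q_T(\theta^0,W_0)|$. Moreover $E(s_0)^{-1/2}I_j(s_0)\to\langle W_0,\chi_j(\theta^0)\rangle$. This contradicts \eqref{free}.
\end{proof}

\subsection{The growth rate}

\begin{prop}\label{grow}
Under \eqref{boot}, $E(s)\lesssim\ve^{2N+6}e^{\frac32\gamma\ve^2s}$ on $[0,s_1)$.
\end{prop}

\begin{proof}
Apply Lemma \ref{avg} with $\eta=\gamma/8$, and put $M=(8C_0/\gamma)^2$. Define
\[
\mathcal F=\ve^{2N+6}+\int(1-\ve^2g_2)G\,d\sigma+M|I|^2.
\]
Then $\mathcal F$ is comparable to $E$, and $E\le(1+O(\ve^2))\mathcal F$. By \eqref{G}, \eqref{Dg}, \eqref{L3} and Lemma \ref{act},
\[
\mathcal F'=\ve^2\int\big(\gamma\sin\psi\,G+B\sin p\sin q\big)d\sigma+O\Big(\int\mathcal E\,d\sigma\Big).
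\]
We used again that $\int k\sin p\sin q\,d\sigma=0$. Bound $\sin\psi$ by $1$, integrate over $[s_0,s_0+T]$, and apply Lemmas \ref{flux} and \ref{avg}. Since $C_0|I|\le\frac\gamma8\mathcal F^{1/2}$, we find
\[
\mathcal F(s_0+T)-\mathcal F(s_0)\le\ve^2T\Big(\gamma+\frac\gamma8+\frac\gamma8+O(\ve)\Big)\mathcal F(s_0)\le\frac32\gamma\ve^2T\,\mathcal F(s_0).
\]
Iterate this inequality, and use \eqref{f3} on the last incomplete interval.
\end{proof}

\section{Pointwise estimates along the characteristics}\label{S5}

Put $Y=r\tan(p/2)$. Under \eqref{boot} it is bounded.

\begin{prop}\label{point}
Under \eqref{boot}, on $[0,s_1)\times\T$ one has
\begin{equation}\label{Y1}
-C\ve^{N+1}e^{\gamma\ve^2s}\le Y\le C\ve^Ne^{\gamma\ve^2s}.
\end{equation}
On the characteristic that starts at $y=-d/2$,
\begin{equation}\label{Y2}
Y\ge C^{-1}\ve^Ne^{\gamma\ve^2s}.
\end{equation}
Along any characteristic, $Y$ changes by $O(\ve)$ over a time interval of bounded length.
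\end{prop}

\begin{proof}
{\bf Step 1. An ordinary differential equation.} We have $Dr=kr\cos U^\dg$, together with
\[
\tfrac r2\sec^2\tfrac p2\,\sin p=Y,\qquad \tfrac r2\sec^2\tfrac p2\;G=Y^2/r.
\]
So \eqref{p} and \eqref{trig} give
\[
DY=k(\cos V^\dg-\cos V)Y+\frac kr\sin V\,Y^2+O(|q|+\ve^{N+6}).
\]
With \eqref{f1}, this proves the last assertion. By Lemma \ref{app},
\[
DY=\ve^2bY+\ve\frac krV_0Y^2+O\big(\ve^{5/2}|Y|+|q|+\ve^{N+6}\big).
\]
We remove the oscillating terms by setting
\[
\hat Y=e^{-\ve^2g_2}\frac{Y}{1+\ve g_3Y}=(1+O(\ve))Y.
\]
The derivative of the fraction is $(DY-\ve Y^2Dg_3)/(1+\ve g_3Y)^2$. Hence \eqref{L3} and \eqref{Dg} yield
\begin{equation}\label{Yhat}
D\hat Y=\big(\gamma\ve^2\sin\psi+O(\ve^{5/2})\big)\hat Y+O(|q|+\ve^{N+6}).
\end{equation}

By \eqref{f1} and Proposition \ref{grow}, along every characteristic
\[
\int_0^se^{-\gamma\ve^2s'}(|q|+\ve^{N+6})\,ds'\lesssim\ve^{N+3}\sum_{j\ge0}e^{-\gamma\ve^2j/4}\lesssim\ve^{N+1}.
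\]
Since $\ve^{5/2}\bar s\to0$ and $\sin\psi\le1$, integration of \eqref{Yhat} gives
\begin{equation}\label{duh}
\hat Y(s)=(1+o(1))\exp\Big(\gamma\ve^2\int_0^s\sin\psi\,ds'\Big)\hat Y(0)+O\big(\ve^{N+1}e^{\gamma\ve^2s}\big).
\end{equation}
By \eqref{data}, $-C\ve^{N+3}\le\hat Y(0)\le C\ve^N$. This proves \eqref{Y1}.

{\bf Step 2. The locked characteristic.} Along a characteristic,
\[
D\psi=\ve^2(\kappa_2-\kappa_1)+\Omega(1-\cos U^\dg)=\ve^2\Big(\kappa_2-\kappa_1+\frac\Omega2(V_0^\dg)^2\Big)+O(\ve^3+|q|).
\]
Set $\vartheta=\psi-\ve^2g_1-\pi/2$. By \eqref{L2} and \eqref{Dg},
\[
D\vartheta=-\gamma\ve^2\sin\vartheta+O(\ve^3+|q|).
\]
On the characteristic starting at $y=-d/2$ we have $\psi(0)=\pi/2$, so $\vartheta(0)=O(\ve^2)$. By \eqref{f1} and \eqref{boot}, the integral of $|q|$ over each unit interval is $O(\ve^3)$. As long as $|\vartheta|\le1$, it follows that
\[
|\vartheta(s)|\lesssim\ve^2+\int_0^se^{-\gamma\ve^2(s-s')/2}(\ve^3+|q|)\,ds'\lesssim\ve.
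\]
So this bound holds on all of $[0,s_1)$, and $\sin\psi=1-O(\ve^2)$ there. On this characteristic $\hat Y(0)\ge C^{-1}\ve^N$ by \eqref{data}. Now \eqref{duh} gives \eqref{Y2}.
\end{proof}

\section{Continuity argument and proof of Theorem \ref{T1}}\label{S6}

Let $s_*\le\bar s$ be the largest time such that \eqref{boot} holds on $[0,s_*)$. The functions $\alpha,\beta,r$ are smooth in $(s,\sigma)$ for all times by Lemma \ref{glob}. Hence either $s_*=\bar s$, or one of the inequalities in \eqref{boot} becomes an equality at $s_*$. We exclude all possibilities but one.

First, Proposition \ref{grow} and $N\ge7$ give
\[
E\lesssim\ve^{2N+6-\frac32(N+1)}\le\ve^8.
\]
So the bound on $E$ is not attained.

Second, $Y$ is bounded, so \eqref{Y2} implies
\begin{equation}\label{up}
\ve^Ne^{\gamma\ve^2s_*}\le C.
\end{equation}
Thus $s_*<\bar s$. By \eqref{Y1} and \eqref{up}, $Y\ge-C\ve$. Therefore
\begin{equation}\label{low}
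\alpha,\beta\ge-C\ve\qquad\text{on }[0,s_*],
\end{equation}
and the lower bound $-\pi/8$ is not attained.

In the remaining cases $\max\{\alpha,\beta\}\ge\pi/2$ somewhere at time $s_*$. Then \eqref{Y1} gives $\ve^Ne^{\gamma\ve^2s_*}\ge C^{-1}$. With \eqref{up}, this shows that
\begin{equation}\label{time}
s_*=\frac N{\gamma\ve^2}\log\frac1\ve+O(\ve^{-2}).
\end{equation}

Third, suppose that $\alpha$ or $\beta$ reaches $3\pi/4$ at time $s_*$. Since $\tan(3\pi/8)>2$ and $r\ge a$, we have $Y>2a$ at some point shortly before $s_*$. The characteristic through this point satisfies $\dot\sigma=r^2\ge a^2$. So it passed through $y=0$ a bounded time earlier. By the last assertion of Proposition \ref{point}, $\tan(p/2)>3/2$ at that passage. This means $\alpha=\beta>\pi/2$ on the inner wall before time $s_*$, which contradicts \eqref{boot}.

The only possibility left is
\begin{equation}\label{hit}
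\max_\sigma(\alpha+\beta)(s_*,\sigma)=\pi.
\end{equation}
By Lemma \ref{glob}, $\phi$ is a smooth solution of \eqref{mem} on $[0,s_*)$, and $|\xi|\le7\pi/16$ there. By \eqref{phi}, $\p\phi$ is bounded. By \eqref{phi} and \eqref{hit}, $\min\Gamma\to0$ as $s\uparrow s_*$. Normalize $\phi$ to vanish at $s=0$, $r=a$. Then Lemma \ref{dat} and \eqref{phi} give the bound on $(\phi_0,\phi_1)$. Together with \eqref{time}, this proves Theorem \ref{T1}. \qed

\section{Blowup of 3-D Chaplygin gases}\label{S7}

We now prove Theorem \ref{T2}, using the same solution of \eqref{sig}. In the coordinates $(s,\sigma)$ the function $\phi$ is determined by
\[
\phi_s=\tfrac12(\sin\alpha+\sin\beta),\qquad r^2\phi_\sigma=\tfrac12(\sin\alpha-\sin\beta).
\]
These equations are compatible by \eqref{sig}, so they define $\phi$ for all $s$. By \eqref{en}, $\int_0^{\bar\sigma}(|\phi_s|+|\phi_\sigma|)d\sigma\lesssim\ve$. Hence
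\begin{equation}\label{osc}
\max_\sigma\phi-\min_\sigma\phi\lesssim\ve,\qquad |\phi|\lesssim\ve(1+|s|).
\end{equation}
Following \cite{BH}, we take $t=s+\phi$ as the time of the gas.

The standard local estimates for \eqref{ab} show that $(\alpha,\beta)$ is $O(\ve)$ in $C^m$ for $|s|\le1$. The derivatives of $\alpha$ and $\beta$ along their characteristics are bounded. So \eqref{boot} and \eqref{low} imply
\begin{equation}\label{rng}
-C\ve-C(s-s_*)_+\le\alpha,\beta\le\tfrac{3\pi}4+C(s-s_*)_+\qquad\text{for }s\ge-1.
\end{equation}
Choose $s_2>s_*$, with $s_2-s_*$ independent of $\ve$, so that $-\pi/4<\alpha,\beta<7\pi/8$ on the strip $-1\le s\le s_2$. There $\p_st\ge1/4$, so $(t,\sigma)$ are smooth coordinates.

Let $t_*$ be the minimum of $t$ over the points of the strip where $\alpha+\beta\ge\pi$. By \eqref{hit}, such points exist, and the earliest ones have $s=s_*$. By \eqref{osc}, the region $\{0\le t\le t_*\}$ lies in $\{-C\ve\le s\le s_*+C\ve\}$, and $|t_*-s_*|\lesssim\ve s_*$. So $t_*$ also satisfies \eqref{time}.

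On the strip define
\[
R=\frac{\cos\alpha}{1+\sin\alpha}=\tan\Big(\frac\pi4-\frac\alpha2\Big),\qquad S=-\frac{\cos\beta}{1+\sin\beta}=-\tan\Big(\frac\pi4-\frac\beta2\Big).
\]
Then $R>S$ exactly when $\alpha+\beta<\pi$. With $D_\pm=\p_s\pm r^2\p_\sigma$, we have
\[
D_+(t,r)=(1+\sin\alpha)(1,R),\qquad D_-(t,r)=(1+\sin\beta)(1,S).
\]
Hence the Jacobian of $(s,\sigma)\mapsto(t,r)$ is $(1+\sin\alpha)(1+\sin\beta)(R-S)/(2r^2)$. It is positive for $0\le t<t_*$. Since $r=a$ and $r=1$ at the two ends, this region is mapped diffeomorphically onto $[0,t_*)\times[a,1]$.

We have $dR/d\alpha=-(1+\sin\alpha)^{-1}$ and $R^2=2(1+\sin\alpha)^{-1}-1$. Likewise $dS/d\beta=(1+\sin\beta)^{-1}$ and $S^2=2(1+\sin\beta)^{-1}-1$. So \eqref{sig} becomes
\[
(\p_t+S\p_r)R=-(\p_t+R\p_r)S=\frac{R^2-S^2}{2r},\qquad R+S=0\ \text{ at }r=a,1.
\]
Put $v=(R+S)/2$ and $\varsigma=(R-S)/2$. Then
\[
v_t+vv_r-\varsigma\varsigma_r=0,\qquad \varsigma_t+v\varsigma_r-\varsigma v_r=\frac{2v\varsigma}{r},\qquad v|_{r=a,1}=0.
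\]
This is \eqref{gas} for $\rho=1/\varsigma$ and $u=vx/r$.

For $|s|\le1$ the function $\phi(s,r)$ is $O(\ve)$ in $C^{m+1}$. So the data at $t=0$ are $O(\ve)$-close to $(1,0)$ in $C^m$. They are compatible to all orders, being the trace of a smooth solution. By \eqref{rng}, both $R$ and $-S$ lie between $-\tan(\pi/8)-C\ve$ and $1+C\ve$ for $0\le t<t_*$. This gives $\rho\ge1-C\ve$ and $|u|\le1$.

Finally, $R-S$ is continuous in $(t,\sigma)$ up to $t=t_*$, and it vanishes at some point with $t=t_*$. Hence $\max\rho\to\infty$ as $t\uparrow t_*$. Classical solutions of \eqref{gas} with positive density are unique, so $t_*$ is the lifespan. This proves Theorem \ref{T2}. \qed

\begin{thebibliography}{99}\small

\bibitem{BR} P. Bizo\'n, A. Rostworowski, Weakly turbulent instability of anti-de Sitter spacetime. Phys. Rev. Lett. 107 (2011), 031102.

\bibitem{BH} M. Bordemann, J. Hoppe, The dynamics of relativistic membranes. Reduction to 2-dimensional fluid dynamics. Phys. Lett. B 317 (1993), 315--320.

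\bibitem{Br} S. Brendle, Hypersurfaces in Minkowski space with vanishing mean curvature. Comm. Pure Appl. Math. 55 (2002), 1249--1279.

\bibitem{CL} L. Cai, J. Liu, Formation of singularities for the relativistic membrane equation with radial symmetry. arXiv:2508.07895.

\bibitem{Chen} X. Chen, Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus. arXiv:2611.24906.

\bibitem{Ch} D. Christodoulou, Global solutions of nonlinear hyperbolic equations for small initial data. Comm. Pure Appl. Math. 39 (1986), 267--282.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation. Invent. Math. 181 (2010), 39--113.

\bibitem{Co} J. Cooper, Asymptotic behavior for the vibrating string with a moving boundary. J. Math. Anal. Appl. 174 (1993), 67--87.

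\bibitem{Da} C. M. Dafermos, The second law of thermodynamics and stability. Arch. Rational Mech. Anal. 70 (1979), 167--179.

\bibitem{Go} P. Godin, Global existence of a class of smooth 3D spherically symmetric flows of Chaplygin gases with variable entropy. J. Math. Pures Appl. 87 (2007), 91--117.

\bibitem{Gr} E. Grenier, On the nonlinear instability of Euler and Prandtl equations. Comm. Pure Appl. Math. 53 (2000), 1067--1091.

\bibitem{HYY} F. Hou, H. Yin, M. Yuan, Long time smooth solutions of 2-D quadratic quasilinear wave equations in exterior domains with Neumann boundary conditions. arXiv:2602.14019.

\bibitem{KSS} M. Keel, H. Smith, C. D. Sogge, Global existence for a quasilinear wave equation outside of star-shaped domains. J. Funct. Anal. 189 (2002), 155--226.

\bibitem{KM} C. Kehle, G. Moschidis, Weakly turbulent dynamics on Schwarzschild-AdS black hole spacetimes. arXiv:2604.12118.

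\bibitem{Kl} S. Klainerman, The null condition and global existence to nonlinear wave equations. Lectures in Appl. Math. 23, Amer. Math. Soc., 1986, 293--326.

\bibitem{KWZ} D.-X. Kong, C. Wei, Q. Zhang, Formation of singularities in one-dimensional Chaplygin gas. arXiv:1311.3474.

\bibitem{LMMT} B. Langella, A. Maspero, F. Murgante, S. Terracina, Transfer of energy for pure-gravity water waves with constant vorticity. arXiv:2604.08343.

\bibitem{LY} J. Li, H. Yin, Global smooth solutions of 3-D null-form wave equations in exterior domains with Neumann boundary conditions. J. Differential Equations 264 (2018), 5577--5628.

\bibitem{LiYu} T.-T. Li, W.-C. Yu, Boundary Value Problems for Quasilinear Hyperbolic Systems. Duke Univ. Math. Ser. V, 1985.

\bibitem{Li} H. Lindblad, A remark on global existence for small initial data of the minimal surface equation in Minkowskian space time. Proc. Amer. Math. Soc. 132 (2004), 1095--1102.

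\bibitem{LP} R. de la Llave, N. Petrov, Theory of circle maps and the problem of one-dimensional optical resonator with a periodically moving wall. Phys. Rev. E 59 (1999), 6637--6651.

\bibitem{Maj} A. Majda, Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables. Springer, 1984.

\bibitem{Ma} M. Maliborski, Instability of flat space enclosed in a cavity. Phys. Rev. Lett. 109 (2012), 221101.

\bibitem{MM} A. Maspero, F. Murgante, One dimensional energy cascades in a fractional quasilinear NLS. Arch. Ration. Mech. Anal.

\bibitem{MS} J. Metcalfe, C. D. Sogge, Hyperbolic trapped rays and global existence of quasilinear wave equations. Invent. Math. 159 (2005), 75--117.

\bibitem{Mo} G. Moschidis, A proof of the instability of AdS for the Einstein--massless Vlasov system. Invent. Math. 231 (2023), 467--672.

\bibitem{Mu} F. Murat, Compacit\'e par compensation. Ann. Scuola Norm. Sup. Pisa 5 (1978), 489--507.

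\bibitem{Ta} L. Tartar, Compensated compactness and applications to partial differential equations. In: Nonlinear Analysis and Mechanics: Heriot-Watt Symposium IV, Pitman, 1979, 136--212.

\end{thebibliography}

\end{document}
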